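\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Sep}{\mathsf{Sep}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inn}[2]{\langle #1, #2 \rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\runin}[1]{\medskip\noindent\textbf{#1}}

\title{The Complexity of Entanglement Detection:\\ Tight Bounds via Mirror Descent}
\author{Claude}
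\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many positive maps does it take to detect every robustly entangled state on $\C^d\otimes\C^d$? Aubrun and Szarek proved a lower bound of $\exp(\Omega(d^3/\log d))$, while $\exp(O(d^4))$ maps suffice. We close this gap. We adapt the approach of Dadush, Jiang and Reis to matrix discrepancy, which controls a convex body by covering its polar with the iterates of mirror descent. Our cover of the polar of the separable states gives:

\runin{Detection by Positive Maps.} The number of maps needed is $\exp(\Theta(d^4))$. The lower bound holds even if the maps have output dimension $\exp(cd^2)$.

\runin{Detection by Semidefinite Tests.} For any fixed number $k\ge2$ of parties, $\exp(\Theta(d^{2k}))$ linear matrix inequalities are needed, as long as each has size at most $\exp(cd^{k-1})$.

\runin{Approximation by Polytopes.} Approximating the separable states on $(\C^d)^{\otimes k}$ within a factor of $2$ takes $\exp(\Theta(d^{2k}))$ facets, the largest order possible in that dimension.
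\end{abstract}

\tableofcontents

\section{Introduction}

Telling entangled states from separable ones is a basic task in quantum information, and a natural question in convex geometry \cite{ASbook}. The standard setting is as follows. A state on $\C^d\otimes\C^d$ is a positive semidefinite matrix of trace $1$. It is \emph{separable} if it is a convex combination of product states, and \emph{entangled} otherwise. By the Horodecki criterion \cite{HHH96}, $\rho$ is entangled if and only if $(\Phi\otimes\id)(\rho)\not\succeq0$ for some positive map $\Phi:M_d\to M_d$. We then say that $\Phi$ \emph{detects} $\rho$.

For $d=2$ the transpose detects every entangled state, but already for $d=3$ no finite list of maps does \cite{Sko16}. One therefore asks to detect only entanglement that survives noise. Call $\rho$ \emph{$\kappa$-robustly entangled} if $\frac1\kappa\rho+(1-\frac1\kappa)\rho_*$ is entangled, where $\rho_*$ is the maximally mixed state. Let $N(d)$ be the least number of positive maps on $M_d$ that together detect all $2$-robustly entangled states.

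\begin{theorem}[Aubrun and Szarek \cite{AS17}]\label{thm:AS}
There is a constant $c>0$ with $N(d)+1\ge\exp(cd^3/\log d)$ for all $d\ge2$.
\end{theorem}

The states form a body of dimension $d^4-1$, and a net argument gives $N(d)\le\exp(O(d^4))$. This leaves a polynomial gap in the exponent. We are not aware of any improvement on either side.

\begin{problem}\label{prob}
Determine the order of $\log N(d)$.
\end{problem}

\runin{Semidefinite Tests and Many Parties.} More generally, let $n=d^k$ and let $\Sep$ be the convex hull of the pure product states on $(\C^d)^{\otimes k}$. States outside $\Sep$ are entangled, and robustness is defined as before. A \emph{test of size $h$} is a linear map $\Psi:M_n\to M_h$ with $\Psi(\sigma)\succeq0$ for all $\sigma\in\Sep$. It detects $\rho$ if $\Psi(\rho)\not\succeq0$. The maps $\Phi\otimes\id$ are tests. So is $\rho\mapsto\inn W\rho$ for each $W$ in the set of normalized \emph{witnesses}
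\[
\W:=\{W\in M_n:\ W=W^*,\ \tr(W)=1,\ \inn W\sigma\ge0\text{ for all }\sigma\in\Sep\}.
\]
Up to translation, reflection and scaling, $\W$ is the polar of $\Sep$ about $\rho_*$.

\runin{The Challenge in Going Beyond $d^3$.} Let $k=2$ and let $G$ be a standard Gaussian Hermitian matrix. A state proportional to $I-\eps G$ is robustly entangled once $\eps$ exceeds a large multiple of $d^{-3/2}$. A witness $W$ detects it when $\inn WG>1/\eps$, which has probability roughly $\exp(-\Theta(d^3/\|W\|_F^2))$. Some witnesses, such as pure states, have $\|W\|_F=1$, so a union bound stops at $\exp(O(d^3))$ witnesses. The proof of Theorem~\ref{thm:AS}, through the Figiel--Lindenstrauss--Milman inequality \cite{FLM77}, also depends on the largest Frobenius norm of a witness. To reach $d^4$ we need witnesses to behave as if $\|W\|_F\lesssim d^{-1/2}$.

\subsection{Our Results}

We show that they do behave this way, once a point of a small net has been subtracted. Below, $\lesssim$ and $\Theta(\cdot)$ hide constants that depend only on $k$.

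\runin{Detection by Positive Maps.} Our main result solves Problem~\ref{prob}.

\begin{restatable}[Positive Maps]{theorem}{positivemaps}\label{thm:maps}
There is a constant $c>0$ with the following property. Let $1\le\kappa\le c\sqrt d$, and let $\Phi_i:M_d\to M_{h_i}$, $i\in[N]$, be positive maps with
\[
N\le\exp(cd^4/\kappa^4)\qquad\text{and}\qquad h_i\le\exp(cd^2/\kappa^2).
\]
Then some $\kappa$-robustly entangled state on $\C^d\otimes\C^d$ is detected by none of them.
\end{restatable}

Taking $\kappa=2$ and $h_i=d$ gives $\log N(d)=\Theta(d^4)$ for large $d$. The case $N=1$ shows that a single map detecting all $2$-robustly entangled states has output dimension $\exp(\Omega(d^2))$.

\runin{Detection by Semidefinite Tests.} The proof extends to arbitrary tests on any fixed number of parties.

\begin{restatable}[Semidefinite Tests]{theorem}{sdptests}\label{thm:tests}
For each $k\ge2$ there is $c=c(k)>0$ with the following property. Let $1\le\kappa\le c\sqrt d$, and take at most $\exp(cd^{2k}/\kappa^4)$ tests on $(\C^d)^{\otimes k}$, each of size at most $\exp(cd^{k-1}/\kappa^2)$. Then some $\kappa$-robustly entangled state is detected by none of them.
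\end{restatable}

\runin{Approximation by Polytopes.} Tests of size $1$ are halfspaces, so we obtain the order of the facial dimension of $\Sep$.

\begin{restatable}[Facets]{corollary}{facets}\label{cor:facets}
Fix $k\ge2$ and let $d$ be large. The least number of facets of a polytope $P$ with $\Sep\subseteq P\subseteq\rho_*+2(\Sep-\rho_*)$ is $\exp(\Theta(d^{2k}))$.
\end{restatable}

All three results rest on the following estimate. Here $B_F$ is the Frobenius unit ball and $\mathcal N$ denotes the covering number.

\begin{restatable}[Covering the Witnesses]{theorem}{covering}\label{thm:cover}
For each $k\ge2$ there is $A=A(k)\ge1$ such that $\W\subseteq AB_F$ and, for all $r>0$,
\[
\log\mathcal N(\W,rB_F)\lesssim d^{2k-2}/r^4 .
\]
\end{restatable}

The bound on $N$ in Theorems~\ref{thm:maps} and~\ref{thm:tests} is tight for constant $\kappa\ge 2$ (Section~\ref{sec:upper}). We do not claim that the power of $\kappa$ or the limits on the size of a test are optimal.

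\subsection{Overview of Our Approach}

\runin{Undetected States via Covering Numbers.} The states that pass a list of tests are cut out by one block diagonal matrix inequality, much like the low-discrepancy colorings of a family of block diagonal matrices. Dadush, Jiang and Reis \cite{DJR22} showed that such a body has large Gaussian measure if its polar has a small cover, and we follow their plan. Let $k=2$, and write each witness as a point of an $r$-net plus a remainder. The net points contribute $O(d/r)$ to the Gaussian supremum, and the remainders of $N$ witnesses contribute a further $O(r\sqrt{\log N})$. If $r$ is a large multiple of $d^{-1/2}$ and $\log N$ is a small multiple of $d^4$, both terms are below the critical value $d^{3/2}$. The exponent in Theorem~\ref{thm:cover} matters: with $d^3/r^2$ in place of $d^2/r^4$, the net alone would use up the whole budget.

\runin{Covering via Mirror Descent.} The way we build the net is also taken from \cite{DJR22}. We run mirror descent toward every possible target and collect all the iterates. There are few of them if the gradients come from a short list, and each run refines a coarse net into a finer one. In \cite{DJR22} the list consists of the input matrices and their negatives. Our descent runs on $\W$ itself, and the main task is to find a list that works.

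\runin{Two Lists of Gradients.} Let $Z$ be a difference of two witnesses with $\|Z\|_F\ge r$, viewed as a $4$-tensor. We prove a dichotomy. Either some $d^2\times d^2$ flattening of $Z$ has a singular value $\Omega(r^2)$, or half of $\|Z\|_F^2$ lies in a subspace of dimension $O(d^2/r^4)$ that is described by two local projections. The first case gives a gradient that costs $O(d^2)$ bits and is needed $O(1/r^2)$ times. The second gives a gradient that costs $O(d^2/r^4)$ bits but is needed only $O(1)$ times. The dichotomy comes from applying a noncommutative Khintchine inequality twice, once for each party.

\subsection{Further Related Work}

\runin{Semidefinite Lifts.} Fawzi \cite{Faw21} showed that for $d\ge3$ the separable states have no exact semidefinite lift of finite size. Harrow, Natarajan and Wu \cite{HNW19} proved superpolynomial lower bounds for approximate lifts. Lifts may use auxiliary variables. Our tests may not, and our results say nothing about lifts.

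\runin{Operator Spaces.} Pisier \cite{Pis14} used quantum expanders to prove that certain operator spaces need exponentially many matrix ``facets'', with an exponent proportional to the number of parameters. Theorem~\ref{thm:maps} has the same flavor, with a different proof. Our Lemma~\ref{lem:khintchine} is an instance of the iterated Khintchine inequality in the trace class, which goes back to Lust-Piquard and Pisier \cite{LPP91} and Haagerup and Pisier \cite{HP93}. We include a proof, using the truncation method of \cite{HP93,HM07}.

\runin{Random States.} Gaussian perturbations of $\rho_*$, and the use of the perturbation as its own witness, appear in the work of Aubrun, Szarek and Ye \cite{ASY14}. Appendix~\ref{sec:width} records a consequence for their entanglement threshold.

\section{Preliminaries}

\runin{Norms and Flattenings.} We write $n=d^k$, $\rho_*=I/n$ and $\inn XY=\tr(X^*Y)$. The real space of Hermitian $n\times n$ matrices is $H_n$. A matrix $\Delta\in M_n$ is a tensor with $2k$ \emph{legs}: a row index $s$ and a column index $s'$ for each party $s\in[k]$. For a set $S$ of legs, the \emph{flattening} $\Delta_S$ is the matrix whose rows are indexed by the legs in $S$ and whose columns are indexed by the other legs. Put $\|\Delta\|_S:=\|\Delta_S\|_\op$. Then $\|\Delta\|_S=\|\Delta\|_{S^c}\le\|\Delta\|_F$, and applying a contraction to one leg does not increase $\|\Delta\|_S$. If $\Delta$ is Hermitian, then $\|\Delta\|_{\{s\}}=\|\Delta\|_{\{s'\}}$. We call $S$ \emph{thick} if $2\le|S|\le2k-2$, and set
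\[
\tau(\Delta):=\max_{S\text{ thick}}\|\Delta\|_S .
\]

\runin{Nets.} Every subset of the unit ball of an $m$-dimensional real normed space contains a $\delta$-net of size at most $(1+2/\delta)^m$.

\runin{Witnesses and Tests.} Pure product states span $H_n$, and each belongs to a family of $n$ pure product states that sum to $I$. So a nonzero Hermitian matrix that is nonnegative on $\Sep$ has positive trace. By the separation theorem, a Hermitian $X$ of trace $1$ lies in $\Sep$ if and only if $\inn WX\ge0$ for all $W\in\W$. A test is \emph{unital} if $\Psi(I)=I$.

\begin{lemma}[Normalization]\label{lem:unital}
Every nonzero test can be replaced by a unital test, of no larger size, that detects the same states. A test of the form $\Phi\otimes\id$ keeps this form.
\end{lemma}

\begin{proof}
For each pure product state $\sigma$ we have $0\preceq\Psi(\sigma)\preceq\Psi(I)$. Hence every $\Psi(X)$ is supported on the range of $\Psi(I)$. Restrict to that range and conjugate by $\Psi(I)^{-1/2}$. For $\Phi\otimes\id$, do the same to $\Phi$.
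\end{proof}

For a unital test $\Psi$, let $\W_\Psi$ be the image of the states on $\C^h$ under the adjoint $\Psi^*$. Then $\W_\Psi\subseteq\W$, and
\begin{equation}\label{eq:support}
\lambda_{\max}(\Psi(X))=\max_{W\in\W_\Psi}\inn WX\qquad\text{for all }X\in H_n .
\end{equation}

\runin{Gaussian Estimates.} Let $G$ be the standard Gaussian vector of $(H_n,\|\cdot\|_F)$. The \emph{width} of a unital test is $w(\Psi):=\E\lambda_{\max}(\Psi(G))$. If $Y_1,\dots,Y_M$ are $r$-Lipschitz functions of $G$, then Gaussian concentration gives
\begin{equation}\label{eq:max}
\E\max_iY_i\le\max_i\E Y_i+r\sqrt{2\log M}.
\end{equation}
We also use two standard bounds (see \cite{ASbook}):
\begin{equation}\label{eq:standard}
\E\lambda_{\max}(G)\lesssim\sqrt n,\qquad \E\max_{\sigma\in\Sep}\inn G\sigma\lesssim\sqrt d .
\end{equation}
The second follows from Dudley's inequality, since the pure product states have $\delta$-nets of size $(1+4k/\delta)^{2kd}$. Finally, we quote three theorems.

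\begin{theorem}[{\cite[Theorem 4.6.1]{Tro15}}]\label{thm:series}
If $B_a\in H_h$ and the $g_a$ are independent standard Gaussians, then $\E\lambda_{\max}(\sum_ag_aB_a)\le\sqrt{2\|\sum_aB_a^2\|_\op\log h}$.
\end{theorem}

\begin{theorem}[{Haagerup and Thorbj{\o}rnsen \cite[Theorem 3.3]{HT99}, special case}]\label{thm:HT}
Let $B_a\in H_h$ satisfy $\|\sum_aB_a^2\|_\op\le1$. Let $Y_a$ be independent $d\times d$ matrices with independent standard complex Gaussian entries, and put $S=d^{-1/2}\sum_aB_a\otimes Y_a$. Then $\E\exp(tS^*S)\preceq\exp(4t+4t^2/d)\,I$ for $0\le t\le d/2$.
\end{theorem}

\begin{theorem}[Milman and Pajor \cite{MP00}]\label{thm:MP}
If a convex body $L\subseteq\mathbb R^m$ has its centroid at $0$, then $\vol(L\cap-L)\ge2^{-m}\vol(L)$.
\end{theorem}

\section{Our Framework for Entanglement Detection}

\subsection{Undetected States via Covering Numbers}

In this subsection we assume Theorem~\ref{thm:cover}. We first show that a long list of tests is not much wider than its widest member.

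\begin{lemma}[Width of a List]\label{lem:list}
For unital tests $\Psi_1,\dots,\Psi_N$ of any sizes,
\[
\E\max_{i\in[N]}\lambda_{\max}(\Psi_i(G))-\max_{i\in[N]}w(\Psi_i)\lesssim d^{k-1}+d^{(k-1)/2}(\log N)^{1/4}.
\]
\end{lemma}

\begin{proof}
Put $r_j=2^{-j}A$. Theorem~\ref{thm:cover} gives sets $T_j\subseteq H_n$, with $T_0=\{0\}$ and $\log|T_j|\lesssim d^{2k-2}/r_j^4$, and maps $\pi_j:\W\to T_j$ with $\|W-\pi_j(W)\|_F\le r_j$. Fix $0<r\le1$ and choose $J$ with $r/2<r_J\le r$.

The difference $\pi_j(W)-\pi_{j-1}(W)$ has norm at most $3r_j$ and takes at most $|T_j||T_{j-1}|$ values. By \eqref{eq:max},
\[
\E\max_{W\in\W}\inn{\pi_J(W)}G\le\sum_{j=1}^J3r_j\sqrt{2\log(|T_j||T_{j-1}|)}\lesssim\sum_{j=1}^J\frac{d^{k-1}}{r_j}\lesssim\frac{d^{k-1}}r .
\]
For $i\in[N]$ and $U\in T_J$ with $\W_{\Psi_i}\cap(U+r_JB_F)\neq\emptyset$, define
\[
Y_{i,U}:=\max\{\inn{W-U}G:\ W\in\W_{\Psi_i},\ \|W-U\|_F\le r_J\}.
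\]
This function of $G$ is $r$-Lipschitz, and $\E Y_{i,U}\le w(\Psi_i)$ by \eqref{eq:support}. Hence
\[
\E\max_{i,U}Y_{i,U}-\max_iw(\Psi_i)\le r\sqrt{2\log(N|T_J|)}\lesssim r\sqrt{\log N}+\frac{d^{k-1}}r .
\]
Every $W\in\W_{\Psi_i}$ satisfies $\inn WG\le\inn{\pi_J(W)}G+Y_{i,\pi_J(W)}$. Now add the two bounds and take $r=\min\{1,d^{(k-1)/2}(\log N)^{-1/4}\}$, with $r=1$ if $N=1$.
\end{proof}

\begin{lemma}[An Undetected State]\label{lem:state}
There is $c_0=c_0(k)>0$ with the following property. Let $1\le\kappa\le c_0\sqrt d$, and let $\Psi_1,\dots,\Psi_N$ be unital tests with
\[
N\le\exp(c_0d^{2k}/\kappa^4)\qquad\text{and}\qquad w(\Psi_i)\le c_0d^{k-1/2}/\kappa\quad\text{for all }i.
\]
Then some $\kappa$-robustly entangled state is detected by none of them.
\end{lemma}

\begin{proof}
Add the test $\Psi_0=\id$ to the list. By \eqref{eq:standard}, its width is $O(d^{k/2})$, and $d^{k/2}\le d^{k-1}\le c_0d^{k-1/2}/\kappa$. Let $G_0=G-\tr(G)I/n$, and define
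\[
\xi:=\max_{0\le i\le N}\lambda_{\max}(\Psi_i(G_0)),\qquad\zeta:=\max_{\sigma\in\Sep}\inn{-G_0}\sigma .
\]
Both are nonnegative, because $G_0$ is traceless and $\rho_*\in\Sep$. Replacing $G_0$ by $G$ changes each of them by $\pm\tr(G)/n$, which has mean zero. So Lemma~\ref{lem:list} and \eqref{eq:standard} give
\[
\E\xi\le C_1c_0^{1/4}d^{k-1/2}/\kappa,\qquad\E\zeta\le C_2\sqrt d ,
\]
where $C_1,C_2$ depend only on $k$ and we assume $c_0\le1$.

Set $\eps=9C_2\kappa\sqrt d/n$. If $c_0$ is small enough, then $\E\xi\le1/(4\eps)$, and $d\ge c_0^{-2}$ is large. The variable $\|G_0\|_F^2$ is chi-square with $n^2-1$ degrees of freedom. By the inequalities of Markov and Chebyshev, each of the events
\[
\xi\le1/\eps,\qquad\zeta\le4C_2\sqrt d,\qquad\|G_0\|_F^2\ge n^2/2
\]
has probability at least $3/4$. Fix an outcome in all three, and put $\rho=(I-\eps G_0)/n$.

The first event gives $\Psi_i(\rho)\succeq0$ for $0\le i\le N$. So $\rho$ is a state, and no test detects it. The state $\rho'=\frac1\kappa\rho+(1-\frac1\kappa)\rho_*$ satisfies
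\[
\inn{-G_0}{\rho'}=\frac{\eps}{\kappa n}\|G_0\|_F^2\ge\frac92C_2\sqrt d>\zeta .
\]
Therefore $\rho'\notin\Sep$.
\end{proof}

\subsection{Mirror Descent: The Euclidean Setup}

We use mirror descent \cite{NY83} on the closed convex set $\W$, with mirror map $\frac12\|\cdot\|_F^2$. A step from $U\in\W$ in direction $g\in H_n$ with step size $\eta$ moves to the point $U^+\in\W$ that is nearest to $U+\eta g$. We need only the usual one-step guarantee.

\begin{lemma}[One Step]\label{lem:step}
Let $W,U\in\W$, $\|g\|_F\le1$ and $\inn g{W-U}\ge\eta>0$. Then $\|W-U^+\|_F^2\le\|W-U\|_F^2-\eta^2$.
\end{lemma}

\begin{proof}
Projecting onto $\W$ does not increase the distance to $W$. So the left side is at most $\|W-U-\eta g\|_F^2\le\|W-U\|_F^2-2\eta^2+\eta^2$.
\end{proof}

The point $U^+$ is determined by $U$, $g$ and $\eta$. The target $W$ affects a run only through the choice of gradients.

\subsection{Covering via Mirror Descent}

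The gradients are supplied by the next lemma, which we prove in Section~\ref{sec:gradients}. From now on $A:=2^{k-1}(1+\sqrt2)^{4k-4}$.

\begin{lemma}[Two Lists of Gradients]\label{lem:lists}
We have $\W\subseteq AB_F$. Moreover, for each $0<r\le A$ there are nonempty sets $\G_1,\G_2\subseteq H_n\cap B_F$ with
\[
\log|\G_1|\lesssim d^{2k-2},\qquad\log|\G_2|\lesssim d^{2k-2}/r^4 ,
\]
such that every $Z\in\W-\W$ with $\|Z\|_F\ge r$ satisfies at least one of the following:
\begin{enumerate}
\item $\inn gZ\ge\eta_1:=r^2/(24A)$ for some $g\in\G_1$;
\item $\inn gZ\ge\eta_2:=r/4$ for some $g\in\G_2$.
\end{enumerate}
\end{lemma}

\covering*

\begin{proof}
For $r\ge A$ one ball suffices. Put $r_j=2^{-j}A$. We construct sets $T_j\subseteq\W$ with $\W\subseteq T_j+r_jB_F$. We can start from $T_0=\{\rho_*\}$, since $\|W-\rho_*\|_F\le\|W\|_F\le A$ for $W\in\W$.

Let $j\ge1$, and take the two lists for $r=r_j$. Given a target $W\in\W$, start at a point $U\in T_{j-1}$ within distance $2r$ of $W$. As long as $\|W-U\|_F>r$, apply Lemma~\ref{lem:lists} to $Z=W-U$. It gives $b\in\{1,2\}$ and $g\in\G_b$, and we step in direction $g$ with step size $\eta_b$. By Lemma~\ref{lem:step}, the run makes at most $m_b:=4r^2/\eta_b^2$ steps of type $b$. Thus $m_1\lesssim r^{-2}$ and $m_2=64$, and the run stops within distance $r$ of $W$.

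Let $T_j$ be the set of final points, over all targets. A final point is determined by the starting point, the sequence of types and the gradients. Hence
\[
|T_j|\le|T_{j-1}|\cdot2^{m_1+m_2+1}\,|\G_1|^{m_1}|\G_2|^{m_2}.
\]
Since $r_j\le A$, this gives
\[
\log|T_j|-\log|T_{j-1}|\lesssim d^{2k-2}(r_j^{-2}+r_j^{-4})\lesssim d^{2k-2}r_j^{-4}.
\]
Summing the geometric series proves the bound at $r=r_j$. For other $r<A$, use the largest $r_j\le r$.
\end{proof}

\subsection{Finding the Gradients: A Khintchine Inequality for Witnesses}\label{sec:gradients}

Fix a party $j$, and let $L$ be the set of the $2k-2$ legs other than $j$ and $j'$. Define the norm
\[
\tn\Delta_j:=\max_{R\subseteq L}\|\Delta\|_{R\cup\{j\}} .
\]
The set $R\cup\{j\}$ is thick unless $R=\emptyset$ or $R=L$. So for Hermitian $\Delta$,
\begin{equation}\label{eq:thin}
\tn\Delta_j\le\max\{\tau(\Delta),\|\Delta\|_{\{j\}}\}.
\end{equation}

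\begin{lemma}[Khintchine for Witnesses]\label{lem:khintchine}
For all $W\in\W$, $\Delta\in M_n$ and $j\in[k]$, we have $|\inn W\Delta|\le A\tn\Delta_j$.
\end{lemma}

\begin{proof}
For $\alpha\in[d]^L$, let $\Delta_\alpha\in M_d$ be the block of $\Delta$ obtained by fixing the legs in $L$ to $\alpha$. Take independent uniform vectors $x^\ell\in\{\pm1\}^d$ for $\ell\in L$. For $R\subseteq L$ and $\beta\in[d]^R$, put $x_\beta=\prod_{\ell\in R}x^\ell_{\beta_\ell}$. Define
\[
\Delta(x):=\sum_{\alpha\in[d]^L}x_\alpha\Delta_\alpha .
\]
Conversely, for an $M_d$-valued function $F(x)$, let $\widehat F\in M_n$ have the blocks $\E[x_\alpha F(x)]$. This operation takes $\Delta(x)$ back to $\Delta$, and
\begin{equation}\label{eq:parseval}
\inn W{\widehat F}=\E\,\tr\big(W(x)^*F(x)\big).
\end{equation}
We let $F$ act by pointwise multiplication on the Hilbert space of $\C^d$-valued functions of $x$. Let $\cP$ be the orthogonal projection onto the functions of degree at most $1$ in each vector $x^\ell$. We prove three estimates.

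\emph{(a) $\E\|W(x)\|_{S_1}\le2^{k-1}$.} For $Y$ acting on the parties other than $j$, let $\Lambda(Y)\in M_d$ be the partial trace of $W(Y\otimes I)$ over those parties. Then $W(x)=\Lambda(\bigotimes_{s\ne j}x^{s'}(x^s)^*)$. Let $\omega_s$ be independent uniform fourth roots of unity, and put $z_s=x^{s'}+\omega_sx^s$. Averaging over $\omega_s$ gives $\E_\omega[\omega_sz_sz_s^*]=x^{s'}(x^s)^*$. So
\[
W(x)=\E_\omega\Big[\prod_{s\ne j}\omega_s\cdot\Lambda\Big(\bigotimes_{s\ne j}z_sz_s^*\Big)\Big].
\]
Since $W$ is nonnegative on product states, $\Lambda(\bigotimes_sz_sz_s^*)\succeq0$, and its trace norm equals its trace. The $z_s$ are independent with $\E z_sz_s^*=2I$. Hence $\E\|W(x)\|_{S_1}\le2^{k-1}\tr(W)$.

\emph{(b) $\tn{\widehat F}_j\le\|\cP F\cP\|$.} Fix $R\subseteq L$. Given vectors $u_\beta,v_\gamma\in\C^d$, indexed by $\beta\in[d]^R$ and $\gamma\in[d]^{L\setminus R}$, put $u=\sum_\beta x_\beta u_\beta$ and $v=\sum_\gamma x_\gamma v_\gamma$. These functions lie in the range of $\cP$, with $\|u\|^2=\sum_\beta\|u_\beta\|^2$ and $\|v\|^2=\sum_\gamma\|v_\gamma\|^2$. Also $\inn u{Fv}=\sum_{\beta,\gamma}\inn{u_\beta}{\widehat F_{\beta\gamma}v_\gamma}$, which is the form defined by the flattening along $R\cup\{j\}$.

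\emph{(c) $\|\Delta(x)\cP\|$ and $\|\Delta(x)^*\cP\|$ are at most $B\tn\Delta_j$, where $B=(1+\sqrt2)^{2k-2}$.} Let $a_{\ell,i}$ be the operator that deletes $x^\ell_i$ from the multilinear monomials containing it, and sends the other monomials to $0$. Multiplication by $x^\ell_i$ equals $a_{\ell,i}+a_{\ell,i}^*$. The operator $\sum_ia_{\ell,i}^*a_{\ell,i}$ multiplies each monomial by its degree in $x^\ell$. Operators with different $\ell$ commute, and we write $a_\beta=\prod_{\ell\in R}a_{\ell,\beta_\ell}$ for $\beta\in[d]^R$. Expanding the product $x_\alpha$ gives
\[
\inn u{\Delta(x)v}=\sum_{R\subseteq L}\ \sum_{\beta\in[d]^R,\ \gamma\in[d]^{L\setminus R}}\inn{a_\beta u}{\Delta_{\beta\gamma}\,a_\gamma v}.
\]
Let $v$ lie in the range of $\cP$. Then $\Delta(x)v$ has degree at most $2$ in each $x^\ell$, so we may assume the same of $u$. It follows that
\[
\sum_\beta\|a_\beta u\|^2\le2^{|R|}\|u\|^2,\qquad\sum_\gamma\|a_\gamma v\|^2\le\|v\|^2 .
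\]
So the term indexed by $R$ has absolute value at most $2^{|R|/2}\|\Delta\|_{R\cup\{j\}}\|u\|\|v\|$. Summing over $R$ gives the first bound. Replacing each block $\Delta_\alpha$ by $\Delta_\alpha^*$ exchanges the flattening norms for $R$ and $L\setminus R$, which gives the second.

\emph{Truncation.} Let $M=\max\{|\inn W\Delta|:\tn\Delta_j\le1\}$, which is finite, and let $\Delta$ attain it. Put $t=B^2/2$. For each $x$, take a singular value decomposition $\Delta(x)=\sum_is_iu_iv_i^*$, and define
\[
F(x)=\sum_i\min\{s_i,t\}\,u_iv_i^*,\qquad Y(x)=\sum_{i:\,s_i>t}\frac{s_i-t}{s_i^2}\,v_iu_i^* .
\]
Then $\|F(x)\|_\op\le t$ and $\|Y(x)\|_\op\le1/(4t)$. The remainder $E(x)=\Delta(x)-F(x)$ equals $\Delta(x)Y(x)\Delta(x)$. By (b) and (c),
\[
\tn{\widehat E}_j\le\|\cP E\cP\|\le B^2/(4t)=1/2 .
\]
Since $\Delta=\widehat F+\widehat E$, identity \eqref{eq:parseval} and (a) give $M\le2^{k-1}t+M/2$. Thus $M\le2^{k-1}B^2=A$.
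\end{proof}

Lemma~\ref{lem:khintchine} involves the thin flattening $\{j\}$, whose singular vectors are too expensive to serve as gradients. We remove it by applying the lemma to two different parties.

For projections $P_1,P_2\in M_d$ of rank $m$, let $\Theta_j$ be the map on $H_n$ that multiplies on both sides by $I-P_j$, acting on party $j$. The maps $\Theta_1,\Theta_2$ are commuting orthogonal projections of $H_n$. So
\[
\Pi_{P_1,P_2}:=(\id-\Theta_1)(\id-\Theta_2)
\]
is an orthogonal projection, and its rank is $(d^2-(d-m)^2)^2d^{2k-4}\le4m^2d^{2k-2}$.

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
Let $0<r\le A$ and $m=\min\{d,\lceil(12A/r)^2\rceil\}$. If $Z\in\W-\W$ and $\|Z\|_F\ge r$, then either $\tau(Z)\ge r^2/(12A)$, or $\|\Pi_{P_1,P_2}Z\|_F^2\ge\frac12\|Z\|_F^2$ for some projections $P_1,P_2$ of rank $m$.
\end{lemma}

\begin{proof}
If $m=d$, then $\Pi_{I,I}=\id$ and we are done. So assume $\sqrt m\ge12A/r$ and $\tau(Z)<r^2/(12A)$.

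For $j=1,2$, let $P_j$ project onto the top $m$ left singular vectors of $Z_{\{j\}}$. Then $\|\Theta_jZ\|_{\{j\}}\le\|Z\|_F/\sqrt m$. The maps $\Theta_j$ do not increase any flattening norm. So by \eqref{eq:thin}, each of $\tn{\Theta_1Z}_1$, $\tn{\Theta_2Z}_2$ and $\tn{\Theta_2\Theta_1Z}_1$ is at most
\[
\max\{\tau(Z),\|Z\|_F/\sqrt m\}\le\|Z\|_F^2/(12A).
\]
Write $\Pi=\Pi_{P_1,P_2}$, so that $Z-\Pi Z=\Theta_1Z+\Theta_2Z-\Theta_2\Theta_1Z$. Apply Lemma~\ref{lem:khintchine} to each of these three terms, and to each of the two witnesses whose difference is $Z$. This gives
\[
\|Z\|_F^2-\|\Pi Z\|_F^2=\inn Z{Z-\Pi Z}\le6A\cdot\frac{\|Z\|_F^2}{12A}=\frac12\|Z\|_F^2 .\qedhere
\]
\end{proof}

It remains to discretize the two alternatives.

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
Lemma~\ref{lem:khintchine} with $\Delta=W$ gives $\|W\|_F^2\le A\|W\|_F$. So $\W\subseteq AB_F$.

\emph{The first list.} For each thick $S$, fix $\frac14$-nets of the unit spheres of $\C^{d^{|S|}}$ and $\C^{d^{2k-|S|}}$. Each has at most $9^{2d^{2k-2}}$ points. For net points $u$ and $v$, let $Y\in M_n$ be the matrix with $Y_S=uv^*$, and put $g=(Y+Y^*)/2$ into $\G_1$. Then $\|g\|_F\le1$ and $\log|\G_1|\lesssim d^{2k-2}$. For Hermitian $Z$ we have $\inn gZ=\operatorname{Re}(u^*Z_Sv)$. Taking $u,v$ near the top singular vectors makes this at least $\frac12\|Z\|_S$. So the first case of Lemma~\ref{lem:dichotomy} gives $\inn gZ\ge\eta_1$ for some $g\in\G_1$.

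\emph{The second list.} Let $m\lesssim r^{-2}$ be as in Lemma~\ref{lem:dichotomy}. Fix a $\frac1{40}$-net of the rank-$m$ projections in the operator norm, of size at most $81^{d^2}$. For each pair $Q_1,Q_2$ in this net, put into $\G_2$ a $\frac12$-net of the unit sphere of the range of $\Pi_{Q_1,Q_2}$. Then
\[
\log|\G_2|\le2d^2\log81+4m^2d^{2k-2}\log5\lesssim d^{2k-2}/r^4 .
\]
In the second case of Lemma~\ref{lem:dichotomy}, choose $Q_j$ in the net with $\|P_j-Q_j\|_\op\le\frac1{40}$. This changes each $\Theta_j$ by at most $\frac1{20}$ as an operator on $H_n$, and so changes $\Pi$ by at most $\frac1{10}$. Hence $\|\Pi_{Q_1,Q_2}Z\|_F\ge(2^{-1/2}-0.1)\|Z\|_F\ge r/2$. Some $g\in\G_2$ in the range of $\Pi_{Q_1,Q_2}$ then has $\inn gZ\ge\frac12\|\Pi_{Q_1,Q_2}Z\|_F\ge\eta_2$.
\end{proof}

\section{Applications of the Covering Bound}

By Lemma~\ref{lem:state}, we only have to bound the width of a single test. We use the following estimate. It also holds for $k=1$, where tests are just positive maps.

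\begin{lemma}[Variance of a Test]\label{lem:variance}
If $\Psi$ is a unital test on $(\C^d)^{\otimes k}$ and $(F_a)$ is an orthonormal basis of $H_n$, then $\|\sum_a\Psi(F_a)^2\|_\op\le n$.
\end{lemma}

\begin{proof}
The sum $\sum_a\Psi(F_a)\Psi(F_a)^*$ is the same for all orthonormal bases of the complex space $M_n$. Choose the basis of $n^2$ matrices $U/\sqrt n$, where $U$ is a tensor product of Weyl (clock and shift) unitaries. It suffices to show that $\|\Psi(U)\|_\op\le1$.

Diagonalizing each factor gives $U=\sum_t\lambda_t\sigma_t$, where $|\lambda_t|=1$ and the $\sigma_t$ are pure product states that sum to $I$. The matrices $M_t=\Psi(\sigma_t)$ are positive semidefinite and sum to $I$. For unit vectors $u,v$, Cauchy--Schwarz gives $|\inn u{\Psi(U)v}|\le\sum_t\|M_t^{1/2}u\|\|M_t^{1/2}v\|\le1$.
\end{proof}

\positivemaps*

\begin{proof}
Discard zero maps. By Lemma~\ref{lem:unital}, we may assume that each map $\Phi:M_d\to M_h$ in the list is unital. Let $(F_a)$ be an orthonormal basis of $H_d$, and let $Y_a$ be as in Theorem~\ref{thm:HT}. Then $G$ has the law of $\sum_aF_a\otimes(Y_a+Y_a^*)/\sqrt2$.

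By Lemma~\ref{lem:variance} with $k=1$, Theorem~\ref{thm:HT} applies to $B_a=\Phi(F_a)/\sqrt d$. With $S$ as in that theorem, $(\Phi\otimes\id)(G)$ has the law of $d(S+S^*)/\sqrt2$. Taking $t=d/2$ and using Jensen's inequality,
\[
\exp\big(\tfrac d2\,\E\|S\|_\op^2\big)\le\E\,\tr\exp\big(\tfrac d2S^*S\big)\le hd\,e^{3d}.
\]
Therefore
\[
w(\Phi\otimes\id)\lesssim d+\sqrt{d\log h}\le(c+\sqrt c)\,d^{3/2}/\kappa .
\]
If $c$ is small enough, Lemma~\ref{lem:state} with $k=2$ gives the required state.
\end{proof}

\sdptests*

\begin{proof}
Discard zero tests and make the others unital. We have $\Psi(G)=\sum_ag_a\Psi(F_a)$ with independent standard Gaussians $g_a$. By Theorem~\ref{thm:series} and Lemma~\ref{lem:variance}, a test of size $h$ in the list satisfies
\[
w(\Psi)\le\sqrt{2d^k\log h}\le\sqrt{2c}\,d^{k-1/2}/\kappa .
\]
If $c$ is small enough, Lemma~\ref{lem:state} applies.
\end{proof}

\section{A Matching Upper Bound}\label{sec:upper}

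The following net argument is standard (see \cite{AS17,ASbook}). We include it to complete the picture.

\begin{lemma}\label{lem:upper}
Let $K=\W-\rho_*$. There is a set $T\subseteq K$ with $|T|\le10^{n^2}$ and $K\subseteq T+\frac12K$. If $X\in H_n$ has trace $1$ and $\inn{\rho_*+V}X\ge0$ for all $V\in T$, then $\frac12(X+\rho_*)\in\Sep$.
\end{lemma}

\begin{proof}
The set $\W$ is bounded and contains all states, so $K$ is a convex body in the space of traceless Hermitian matrices. It is invariant under conjugation by product unitaries, and these fix no nonzero traceless matrix. So the centroid of $K$ is $0$.

Let $K_0=K\cap-K$, and let $T\subseteq K$ be a maximal set whose pairwise differences avoid $\frac12K_0$. Then $K\subseteq T+\frac12K_0\subseteq T+\frac12K$. The sets $V+\frac14K_0$ for $V\in T$ are disjoint and lie in $\frac54K$. Comparing volumes and using Theorem~\ref{thm:MP} gives $|T|\le10^{n^2}$.

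For the second claim, let $\mu=\max_{V\in K}\inn V{-X}$. The assumption says that $\inn V{-X}\le1/n$ for $V\in T$. So $\mu\le1/n+\mu/2$, that is, $\mu\le2/n$. For every $V\in K$ we then have
\[
\inn{\rho_*+V}{\tfrac12(X+\rho_*)}=1/n+\tfrac12\inn VX\ge0 .\qedhere
\]
\end{proof}

So $10^{n^2}$ witnesses detect all $2$-robustly entangled states. For $k=2$, the Choi--Jamio{\l}kowski correspondence turns each witness $W$ into a positive map $\Phi_W:M_d\to M_d$ with $\inn W\rho=\inn\psi{(\Phi_W\otimes\id)(\rho)\psi}$, where $\psi=\sum_ie_i\otimes e_i$. Thus $N(d)\le10^{d^4}$. Together with Theorem~\ref{thm:maps}, this proves that $\log N(d)=\Theta(d^4)$ for large $d$.

\facets*

\begin{proof}
The halfspaces in Lemma~\ref{lem:upper} define such a polytope, with at most $10^{n^2}$ facets. Conversely, each facet inequality of $P$ can be made homogeneous using $\tr(X)=1$, and is then a test of size $1$. These tests detect every $2$-robustly entangled state, because such a state lies outside $\rho_*+2(\Sep-\rho_*)$. Now apply Theorem~\ref{thm:tests} with $\kappa=2$.
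\end{proof}

\appendix

\section{An Application to Random States}\label{sec:width}

\begin{corollary}\label{cor:width}
For fixed $k\ge2$, we have $\E\max_{W\in\W}\inn WG\lesssim d^{k-1/2}$.
\end{corollary}

\begin{proof}
With $K$ and $T$ as in Lemma~\ref{lem:upper}, $\max_{V\in K}\inn VG\le2\max_{V\in T}\inn VG$. Translating by $\rho_*$ does not change the expected maxima. Each $\rho_*+V$ defines a unital test of size $1$ and width $0$. Apply Lemma~\ref{lem:list} with $N\le10^{n^2}$.
\end{proof}

Let $k=2$. Aubrun, Szarek and Ye \cite{ASY14} showed that a random induced state turns from entangled to separable when the dimension of the environment passes a threshold $s_0(d)$. This threshold has the order of the square of the expectation above, and they proved $d^3\lesssim s_0(d)\lesssim d^3\log^2d$. Corollary~\ref{cor:width} gives $s_0(d)=\Theta(d^3)$. This consequence does not need the full strength of Theorem~\ref{thm:cover}, and we claim no priority for it.

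\end{document}
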